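\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\mco}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\pos}[1]{[\![#1]\!]}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
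\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The adjoint main conjecture]{Congruence ideals and the Iwasawa main conjecture for adjoint Hilbert modular motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cyclotomic main conjecture for the adjoint of a nearly ordinary Hilbert modular form over any totally real field, under large image and local genericity hypotheses. The result is integral, and it is equivariant for all abelian $p$-extensions. Applications include integral period relations for base change, and an Euler system attached to the adjoint $p$-adic $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field, $p$ a prime, and $f$ a cuspidal Hilbert newform over $F$, nearly ordinary at $p$, with weights $k_\sigma\ge2$ of equal parity. Let $r\colon G_F\to\PGL_2(\mco)$ be its projective $p$-adic Galois representation and $V$ the rank three adjoint representation. At each $\fp\mid p$ there is a $G_\fp$-stable filtration $V^+\subset V^0\subset V$ with graded pieces $\delta_\fp,1,\delta_\fp^{-1}$. Here $\delta_\fp$ has Hodge--Tate weights $k_\sigma-1$, the cyclotomic character $\kappa$ having weight $1$.

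Iyengar, Khare, Manning and Urban \cite{IKMU} use congruence ideals to construct a line in $\bigwedge^{[F:\bbQ]}H^1(F,V)$ that computes $L(1,\ad f)$. They ask for the corresponding classes over abelian extensions of $F$, and for the link with the $p$-adic $L$-function. Behind this question is the main conjecture of Coates--Schmidt \cite{CS} and Greenberg \cite{Gr}. Indeed, Urban \cite{Ur21} has constructed an Euler system that computes the characteristic series of the Selmer group, and his comparison of it with $L$-values rests on a conjecture. In this paper we prove the main conjecture.

Let $F_\infty/F$ be the cyclotomic $\bbZ_p$-extension, $\Gamma$ its Galois group, and $S_0$ the set of primes dividing $p$ or the level of $f$. A bar denotes reduction modulo the uniformizer. Our hypotheses are as follows.
\begin{enumerate}[\quad\rm(H1)]
\item One has $p\ge7$ and $[F(\mu_p):F]>2$, the ring $\mco$ is unramified over $\bbZ_p$, and $r(G_F)\supseteq\PSL_2(\mco)$.
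\item $H^2(F_v,\bar V)=0$ for the primes $v\in S_0$ not dividing $p$.
\item $\bar\delta_\fp\ne1,\bar\kappa$ for all $\fp\mid p$.
\item There is only one prime of $F_\infty$ above each $\fp\mid p$.
\end{enumerate}
Conditions (H1)--(H3) persist in abelian $p$-extensions, and (H4) holds if $p$ is unramified in $F$. For a modular elliptic curve without complex multiplication and a large ordinary prime $p$, the four conditions reduce to $a_\fp^2\not\equiv1\pmod p$.

Let $K/F$ be a finite abelian $p$-extension, unramified outside a finite set $S\supseteq S_0$. Put $K_\infty=KF_\infty$ and $\cG=\Gal(K_\infty/F)$. Let $X$ be the Pontryagin dual of
\[
\ker\Big(H^1(G_{K_\infty,S},V\otimes\bbQ_p/\bbZ_p)\to\prod_{w\mid p}H^1(K_{\infty,w},V/V^+\otimes\bbQ_p/\bbZ_p)\Big).
\]
The dual $\widetilde X$ of the extended Selmer group \cite{Nek}, recalled in Section~\ref{s:L}, fits in an exact sequence
\[
0\longrightarrow X\longrightarrow\widetilde X\longrightarrow\bigoplus_{\fp\mid p}\mco[\cG/\cG_\fp]\longrightarrow0,
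\]
where $\cG_\fp$ is the decomposition group. The last term accounts for trivial zeros.

Fix $\overline{\bbQ}_p\cong\mathbb C$, and let uniformizers correspond to arithmetic Frobenius elements. Let $\nu_\fp$ be the character of $F_\fp^\times$ given by the Weil--Deligne representation of $\delta_\fp^{-1}$. For a finite order character $\chi$ of $\cG$ set
\[
\cL(\chi)=L^S(1,\ad f\otimes\chi)\prod_{\fp\mid p}\gamma(1,\chi_\fp)^{-1}\gamma(1,\chi_\fp\nu_\fp)^{-1},
\]
with Tate's $\gamma$-factors for the standard additive character. The product of the $\gamma(1,\chi_\fp)^{-1}$ contains the factor $z(\chi)=\prod(1-\chi(\fp)^{-1})$, taken over the $\fp$ at which $\chi$ is unramified. Let $\cL^\natural(\chi)$ be $\cL(\chi)$ with that factor omitted. The canonical period is $\Omega_f=\cL^\natural(1)/\mathfrak c_f$, formed with $S=S_0$. Here $\mathfrak c_f$ generates the congruence ideal of $f$ in the Hecke algebra of its weight, specified in Section~\ref{s:L}. Let $W$ be the ring of integers of a large enough finite extension of the completion of $\bbQ_p^{\rm nr}$.

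\begin{theorem}\label{th:main}
Assume {\rm(H1)--(H4)}. There is an element $L_{K,S}\in W\pos{\cG}$ with $\chi(L_{K,S})=\cL(\chi)/\Omega_f$ for all $\chi$, and
\[
\Fitt_{W\pos{\cG}}(\widetilde X\mathbin{\widehat\otimes}W)=(L_{K,S}).
\]
In particular, for $K=F$ one has $(t-1)^{e}\operatorname{char}(X)=(L_{F,S})$, where $t$ generates $\Gamma$ and $e$ is the number of primes above $p$.
\end{theorem}

Earlier work on the conjecture concerns $F=\bbQ$. Hida, Tilouine and Urban \cite{HTU,Ur01} approach the lower bound for the Selmer group through Eisenstein congruences on $\mathrm{GSp}_4$. Loeffler and Zerbes use Euler systems to prove upper bounds, for certain twists in \cite{LZ1} and for the adjoint itself, up to powers of $p$, in \cite{LZ2}; see \cite{KRV} for Hida families. For general $F$, Hida \cite{Hi00} studied $X$ by base change to the layers of $F_\infty$, and $p$-adic $L$-functions are constructed in \cite{Ros}. We know of no earlier divisibility for non-CM forms when $F\neq\bbQ$. Period relations for quadratic base change are due to Tilouine and Urban \cite{TU}; Corollary~\ref{co:periods} gives them for $p$-extensions. We do not treat twists of order prime to $p$.

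The proof uses neither Euler systems nor Eisenstein congruences. It starts from Hida's principle \cite{Hi81} that denominators of normalized $L$-values are caused by congruences. Applied over the layers of $F_\infty$, this shows that in a family of forms a zero of the $L$-function at $\chi$ forces a Selmer class at some power of $\chi$. By raising the level we place $f$, in the limit, in a family whose characteristic series is irreducible. A rigidity argument then identifies the two series up to a substitution $t\mapsto\zeta t^a$, and the Euler factors at the new primes show that the substitution is trivial.

Section~\ref{s:ca} contains the commutative algebra. In Section~\ref{s:L} we construct the algebraic and analytic $L$-functions over deformation rings, and compare them under base change. The family is built, and the theorem proved, in Section~\ref{s:proof}.

\section{Jacobians and rigidity of power series}\label{s:ca}

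In this section $W\supseteq\mco$ is any complete discrete valuation ring of mixed characteristic with algebraically closed residue field, and $\varpi$ is a uniformizer. We enlarge $W$ by finite extensions when needed. Roots of unity have $p$-power order, and $a\sim b$ means that $a$ and $b$ differ by a unit.

\subsection*{Determinants and Jacobians}
A perfect complex over a local ring that is acyclic over the total ring of fractions has a determinant. It is defined up to a unit and is multiplicative in exact triangles. We normalize it so that a square matrix placed in degrees $1,2$ has its usual determinant.

The next result is a form of the inclusion of the Fitting ideal of the cotangent module in the congruence ideal. The argument goes back to Tate \cite{Ta}.

\begin{lemma}\label{le:bezout}
Let $\mathbf R$ be a quotient of a power series ring over $\mco$, with continuous maps to a finite $\mco$-algebra $R$ and to a finite $W$-algebra $\bbT$. Let $j\in\Fitt_R(\Omega_{\mathbf R/\mco}\otimes R)$. There is an element $\Delta\in\mathbf R\otimes_\mco R$, independent of $\bbT$, with the following property. If $x\colon R\to\overline{\bbQ}_p$ has $j(x)\ne0$, then $(1\otimes x)\Delta$ acts on $\bbT\otimes_\mco\overline{\bbQ}_p$ as $j(x)$ times the projector onto the generalized $x$-eigenspace of $\mathbf R$.
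\end{lemma}

\begin{proof}
Write $\mathbf R=\mco\pos{Y_1,\dots,Y_s}/I$. For $g_1,\dots,g_s\in I$ write
\[
g_i(Y)-g_i(Y')=\sum_l a_{il}(Y,Y')(Y_l-Y'_l).
\]
By Cramer's rule the image of $\det(a_{il})$ in $\mathbf R\otimes R$ is killed by every $a\otimes1-1\otimes a$. Under multiplication it maps to the Jacobian of the $g_i$. These Jacobians generate the Fitting ideal, so some $R$-linear combination $\Delta$ of such determinants maps to $j$.

Let $\mathfrak n$ be the ideal generated by the $a-x(a)$. Then $(1\otimes x)\Delta$ is killed by $\mathfrak n$, so it vanishes off the generalized eigenspace. On that eigenspace it is congruent to $j(x)$ modulo the nilpotent ideal $\mathfrak n$, hence is a unit. So $\mathfrak n$ vanishes there.
\end{proof}

\subsection*{Power series}
Put $t=1+T$, and write elements of $W\pos{y,T}=W\pos{y_1,\dots,y_n,T}$ as $B(y,t)$. The \emph{content} $\ct(B)\in W\pos y$ is the greatest common divisor of the coefficients of the powers of $T$. It is multiplicative, and is unchanged by $t\mapsto\zeta t$ and by enlarging $W$. Call $B$ \emph{primitive} if its content is a unit, and \emph{horizontal} if $\bar B$ is a unit times a power of $T$. If $\bar B=T^jB_0$ with $T\nmid B_0$, then for $\zeta$ of large order
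\begin{equation}\label{eq:special}
B(y,\zeta)=(\zeta-1)^j\cdot\big(\text{a series with reduction }B_0(y,1)\big).
\end{equation}
We say that two nonzero series in $y$ \emph{meet} if they have a common prime factor other than the uniformizer.

\begin{lemma}\label{le:irred}
Over a field, let $E$ be a nonzero nonunit power series in $T$. Let $M$ be an $n\times n$ matrix of power series in $y,T$, with $n\ge2$, such that $M_{in}$ and $M_{ni}$ are units for $i<n$. Then $D=\det(EM+\diag(y))$ is irreducible, and it is not a unit times a series in $y$.
\end{lemma}

\begin{proof}
Let $M^0$ be the constant term of $M$. The polynomial $P=\det(M^0+\diag(y))$ has degree one in each variable, so a factorization partitions the variables. The coefficient of $\prod_{l\ne i,n}y_l$ in $P$ is
\[
(y_i+M^0_{ii})(y_n+M^0_{nn})-M^0_{in}M^0_{ni},
\]
which is irreducible. Thus each $y_i$ lies in the same factor as $y_n$, and $P$ is irreducible.

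Absorbing a unit into $M$, assume $E=T^m$. Give $T$ weight $1$ and $y_i$ weight $m$. The initial form of $D$ is prime to $T$ and equals $P$ at $T=1$. So it is irreducible, and then so is $D$. The last claim holds because $D$ becomes the reducible series $y_1\cdots y_n$ at $T=0$.
\end{proof}

The following is a variant of the theorem of Monsky \cite{Mo} on torsion zeros of power series; see also \cite{Se}.

\begin{proposition}\label{pr:rigid}
Let $A,B\in W\pos{y,T}$, with $B$ primitive. Suppose that for infinitely many roots of unity $\zeta$ there is an integer $a_\zeta$ such that $B(y,\zeta)$ and $A(y,\zeta^{a_\zeta})$ meet. Then there are a root of unity $\zeta_0$ and a nonzero limit $a\in\bbZ_p$ of a subsequence of the $a_\zeta$ such that $B$ and $A(y,\zeta_0t^a)$ have a common prime factor that is not horizontal.
\end{proposition}

\begin{proof}
First, suppose that $B(y,\zeta)$ and $A'(y,\zeta)$ meet for infinitely many $\zeta$. We claim that $B$ and $A'$ have a common prime factor that is not horizontal. Some prime factors $B_1$ of $B$ and $A_1$ of $A'$ meet infinitely often, and $B_1$ is not horizontal by \eqref{eq:special}. The ring $W\pos{y,T}/(A_1,B_1)$ has infinitely many primes of dimension $n$. Hence its dimension exceeds $n$, and $A_1\sim B_1$. As $B$ is primitive, such an $A'$ cannot be independent of $t$.

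It now suffices to find $\zeta_0$ and a limit $a$ with $\zeta^{a_\zeta}=\zeta_0\zeta^a$ infinitely often. Write $\bar B=T^jB_0$ as above and let $\mathcal A=W\pos{T,U}/(UT^j-\varpi)$, a regular local ring. After a linear change of the $y_i$, the series $B/T^j\in\mathcal A\pos y$ is a unit times a distinguished polynomial in $y_1$. Form its resultant with $A(y,t')$, an element of $\mathcal A\pos{y_2,\dots,y_n,T'}$. For $\zeta$ of large order and $A(y,\zeta')\neq0$, it vanishes at $(t,t')=(\zeta,\zeta')$ exactly when $B(y,\zeta)$ and $A(y,\zeta')$ meet. By the first paragraph it is not zero. Take a nonzero coefficient and remove the largest power of $U$. This gives $\rho\in\mathcal A\pos{T'}$, nonzero modulo $U$, that vanishes at the points $(\zeta,\zeta^{a_\zeta})$.

Pass to a subsequence with $a_\zeta\to a$, and substitute $t'=t^a(1+T'')$. Write $\rho\equiv T''^s\rho_1 \pmod U$, with $\rho_1\in W\pos{T,T''}$ and $\bar\rho_1(T,0)\ne0$. At our points
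\[
\ord(T)\to0,\qquad \ord(T'')/\ord(T)\to\infty,\qquad \ord(U)\to\ord(\varpi).
\]
So $\ord(\rho_1)\to0$, and the vanishing of $\rho$ bounds $\ord(T'')$ away from zero. Thus $\zeta^{a_\zeta-a}$ has bounded order, and is constant on a subsequence.
\end{proof}

\subsection*{Separating characters}
Let $\cG=G\times\Gamma$, with $G$ a finite abelian $p$-group and $t$ a generator of $\Gamma\cong\bbZ_p$. A hat denotes the group of finite order characters. For $u\in W\pos{\cG}$ and $\chi\in\widehat\cG$, let $u_\chi\in W\pos T$ be the series whose value at $\eta\in\widehat\Gamma$ is $u(\chi\eta)$. This notation extends to fractions and to other coefficient rings.

\begin{lemma}\label{le:separate}
Let $u$ be a unit of the total ring of fractions of $W\pos\cG$. Suppose that for each finite subgroup $H\subset\widehat\cG$ the product $\prod_{\chi\in H}u_\chi$ has no zero or pole in the open unit disc. Then $u\in W\pos\cG[1/p]^\times$.
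\end{lemma}

\begin{proof}
Fix a point $t_0$ of the disc, and let $m(\chi)$ be the order of $u_\chi$ at $t_0$. Only finitely many $m(\chi)$ are nonzero, so $\phi=\sum m(\chi)\chi$ is a locally constant function on $\cG$. The hypothesis at the point $\eta(t)t_0$ says that $\sum_{\chi\in H}m(\chi\eta)=0$. Equivalently, $\int_U\phi\eta^{-1}=0$ for all open subgroups $U$ and all $\eta\in\widehat\Gamma$.

An element of infinite order generates an open subgroup $U$ that injects into $\Gamma$. Every character of $U$ comes from some $\eta$, so $\phi$ vanishes on $U$. Such elements are dense. Hence $\phi=0$, and no $u_\chi$ has a zero or a pole.
\end{proof}

\section{Adjoint $L$-values and Selmer complexes}\label{s:L}

In this section we assume only (H1)--(H3). We write $q_v$ for the norm of a prime $v$, $\Fr_v$ for a Frobenius element, and $S_p$ for the set of primes above $p$.

\subsection*{Deformation rings}
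A \emph{datum} $\cD=(S,\Sigma)$ consists of a finite set $S\supseteq S_0$, a set $\Sigma\subseteq S\setminus S_0$ of odd primes, and for each $v\in\Sigma$ a Borel subgroup containing $\bar r(G_v)$. Let $R_\cD$ classify deformations of $\bar r$ unramified outside $S$, together with $G_v$-stable lifts of the Borel subgroups at $\Sigma\cup S_p$, such that each $\delta_\fp$ is unchanged on inertia. Thus $V^+$, $V^0$, $\delta_v$ and $\nu_v$ are also defined at $v\in\Sigma$.

Besides cyclic base change and local-global compatibility, we use two known results.
\begin{itemize}
\item The ring $R_{(S,\emptyset)}$ is finite over $\mco$, and each of its $\overline{\bbQ}_p$-points $x$ comes from a nearly ordinary cusp form $f_x$ of the same weight as $f$; see \cite{SW} and \cite[\S2.4]{BLGGT}.
\item The Selmer group $H^1_g$ of the adjoint representation of $f_x$ vanishes \cite{Al}.
\end{itemize}
By (H3) the local conditions at $p$ are smooth. Obstruction theory therefore presents $R_{(S,\emptyset)}$ with no more relations than generators. So this ring is a flat, reduced complete intersection, and is a Hecke algebra. The ideal $(\mathfrak c_f)$ is the congruence ideal of $R_{(S_0,\emptyset)}$ at $f$. As the ring is a complete intersection, it is also the Fitting ideal of the cotangent module.

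Call a local $R_\cD$-algebra $R$ \emph{classical} if it is reduced, finite and flat over $\mco$, and each $v\in\Sigma$ is either \emph{regular}, meaning $\bar\delta_v^2\ne1$, or \emph{Steinberg}, meaning $\delta_v=\kappa$ over $R$. Fix such an $R$, and now let $V$ denote the adjoint representation over $R$. The extension $K/F$ is assumed unramified outside $S\setminus\Sigma$.

\subsection*{Selmer complexes}
Let $M$ be a representation of $\cG$ over $R$, or $R\pos\cG$ with the tautological action. Let $C(M)$ be the Selmer complex \cite{Nek} of $V\otimes M$ on $G_{F,S}$ with the following local conditions.
\begin{itemize}
\item At $\fp\mid p$, take $\RG(F_\fp,V^+\otimes M)$.
\item At $v\in\Sigma$, take the pullback of $\RG(F_v,V^0\otimes M)\to\RG(F_v,M)$ to the unramified cohomology $\RG(G_v/I_v,M^{I_v})$.
\item At the other primes of $S$, impose no condition.
\end{itemize}
Define $C^\natural(M)$ by using the second recipe at $p$ as well. For $M=R\pos\Gamma$, define $C^\flat$ by using at $\fp$ the pullback to $\RG(\Gamma_\fp,M)$. Put $Z=\prod_\fp(t_\fp-1)$, where $t_\fp$ generates the decomposition group $\Gamma_\fp$.

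Modulo the maximal ideal, the complexes $C(R\pos\cG)$, $C^\natural(R)$ and $C^\flat$ have $H^0=H^3=0$, because $\bar V$ and $\bar V(1)$ have no invariants. Their Euler characteristic is $-2[F:\bbQ]+\sum_\fp2[F_\fp:\bbQ_p]=0$. So they are represented by square matrices in degrees $1,2$. Denote the determinants by
\[
A\in R\pos\cG,\qquad J\in R,\qquad A^\flat\in R\pos\Gamma.
\]
At the point $f$, with $\Sigma=\emptyset$, the module $\widetilde X$ is by definition the dual of $H^1(C(\mco\pos\cG)\otimes\mco\pos\cG^\vee)$. It is the cokernel of the transposed matrix, so its Fitting ideal is $(A)$.

For a finite subgroup $H\subset\widehat\cG$, let $F_H$ be the field it cuts out, and let $J_H\in R$ be the element $J$ formed over $F_H$.

\begin{lemma}\label{le:selmer}
The following statements hold.
\begin{enumerate}[\quad\rm(1)]
\item The ideal $\Fitt_R(\Omega_{R_\cD/\mco}\otimes R)$ is generated by $J\prod_{v\in\Sigma}(1-q_v^{-1})$, and $J$ is nonzero at each point of $R$.
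\item If $H_0\subseteq H$ and each $\chi\in H\setminus H_0$ is nontrivial on every $G_\fp$, then
\[
J_H\sim J_{H_0}\prod_{\chi\in H\setminus H_0}A(\chi)/z(\chi).
\]
\item For $\cG=\Gamma$ one has $A\sim ZA^\flat$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $C'$ be $C^\natural(R)$ with the conditions at $\Sigma$ enlarged to $\RG(F_v,V^0)$. This multiplies the determinant by $\prod(1-q_v^{-1})$. For a finite $R$-module $N$, the group $H^1(C'\otimes N)$ classifies lifts of type $\cD$ to $R\oplus N$. So the transposed matrix of $C'$ presents $\Omega_{R_\cD/\mco}\otimes R$. At a point $x$ one has $\delta_v\ne1$, so a first order deformation determines its Borel subgroups. It lies in $H^1_g=0$, whence $J(x)\neq0$.

(2) Let $M_0\subseteq M$ be the modules induced from the trivial representations over $F_{H_0}$ and $F_H$. By Shapiro's lemma, $J_H/J_{H_0}$ is the determinant of the cone $C''$ of $C^\natural(M_0)\to C^\natural(M)$. With $N_\fp=M^{I_\fp}/M_0^{I_\fp}$, there is an exact triangle
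\[
C(M/M_0)\longrightarrow C''\longrightarrow\bigoplus_\fp\big[N_\fp\xrightarrow{\Fr_\fp-1}N_\fp\big],
\]
the last term in degrees $0,1$. Its determinant is $\prod z(\chi)^{-1}$. Filtering $M/M_0$ by characters shows that the first term has determinant $\prod A(\chi)$.

(3) By (1) and (2), $A$ is not a zerodivisor. The cone of $C\to C^\flat$ is $\bigoplus\RG(\Gamma_\fp,R\pos\Gamma)$, which has determinant $Z^{-1}$.
\end{proof}

For a point $x$ of $R$ set
\[
\cL_x(\chi)=L^S(1,\ad f_x\otimes\chi)\prod_{\fp\mid p}\gamma(1,\chi_\fp)^{-1}\prod_{v\in\Sigma}L_v(1,\chi)\prod_{v\in\Sigma\cup S_p}\gamma(1,\chi_v\nu_v)^{-1}.
\]
Define $\cL_x^\natural(\chi)$ by omitting $z(\chi)$. It is finite and nonzero, by the nonvanishing of cuspidal $L$-functions at $s=1$.

\begin{lemma}\label{le:euler}
Let $t_v\in\cG$ be the Frobenius at a prime $v\nmid p$ unramified in $K$, and write $\delta=\delta_v(\Fr_v)$. Consider the following changes of datum.
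\begin{enumerate}[\quad\rm(1)]
\item Add $v\notin S$ to $S$, and put $P_v(Y)=\det(1-Yq_v^{-1}\Fr_v\mid V)$.
\item Add a regular $v\notin S$ with $q_v\equiv1\bmod p$ to both $S$ and $\Sigma$, and put $P_v(Y)=(1-Y\delta/q_v)(1-Y/\delta)$. Then $P_v(t_v)$ is a unit.
\item Remove a Steinberg prime $v$ from $\Sigma$, and put $P_v(Y)=1-Y/q_v^2$.
\end{enumerate}
Each change multiplies $A$ and $A^\flat$ by $P_v(t_v)$ and $J$ by $P_v(1)$, up to units. It multiplies $\cL_x(\chi)/\cL_x^\natural(1)$ by $P_v(\chi(v))/P_v(1)$, up to a fixed power of $\chi(v)$.
\end{lemma}

\begin{proof}
For an unramified character with Frobenius value $u$, unramified cohomology has determinant $(1-u)^{-1}$, and its cone in the full local cohomology has determinant $1-u/q_v$. Apply this to the pieces added to, or removed from, the local condition. The last claim follows from $\gamma(1,\mu)=\varepsilon(1,\mu)(1-\mu(v)/q_v)/(1-\mu(v)^{-1})$ for unramified $\mu$.
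\end{proof}

\subsection*{The $p$-adic $L$-function}
The point of the next result is that it has no denominator, whatever the field and the level.

\begin{proposition}\label{pr:L}
Suppose $\bar r(\Fr_v)\ne1$ for $v\in\Sigma$. There is an element $\theta\in(R\otimes W)\pos\cG$ with
\[
\theta(x,\chi)=J(x)\,\cL_x(\chi)/\cL_x^\natural(1)\qquad\text{for all $x$ and $\chi$.}
\]
For $\cG=\Gamma$ one has $\theta=Z\theta^\flat$ with $\theta^\flat$ integral. If $F\ne\bbQ$ and $K/F$ is unramified at $p$, the numbers $J(x)\cL_x^\natural(\chi)/\cL_x^\natural(1)$ are likewise the values of an element $\theta^\natural\in(R\otimes W)[\Gal(K/F)]$. The ring $W$ does not depend on $\cD$ or $R$.
\end{proposition}

\begin{proof}
We use the doubling method \cite{GPR}, with sections at $p$ as in \cite{BS,Li}. Additive measures are self-dual, $d^\times a=da/|a|$, and $\SL_2$ has its Tamagawa measure. We ignore factors $c\chi(\alpha)$, where $c\in W^\times$ and the id\`ele $\alpha$ are independent of $x$ and $\chi$. These include signs, powers of $2$, and powers of $q_v^{1/2}$ for $v\nmid p$.

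\emph{The Eisenstein series.} Consider the representation of $\mathrm{Sp}_4$ induced, without normalization, from $\chi(\det)|\det|^2$ on the Siegel parabolic. Restricting a local section to the open orbit of $\SL_2\times\SL_2$ gives a function $h_v$ on $\SL_2(F_v)$. Write Fourier indices as $\beta=\sm a{b/2}{b/2}c$. Let $O_v\supset\mathfrak m_v$ be the local integers and their maximal ideal. Choose sections as follows.
\begin{itemize}
\item At real places take the holomorphic section of weight two. Outside $S$ take the spherical section adapted to the additive character.
\item At $v\in S\setminus(\Sigma\cup S_p)$ take the section supported on the open orbit for which $h_v$ is the idempotent of the following group $U_v$. Its elements have diagonal entries in $1+\mathfrak m_v^i$ and other entries in $\mathfrak m_v^j$, where $j\gg i\gg0$.
\item At $v\in\Sigma\cup S_p$ take the section supported on the big cell and given there by the Fourier transform of $\Phi_v(\beta)=1_{\mathfrak m_v}(a)\,\phi_v(b)\,1_{O_v}(c)$. Here $\phi_v=1_{1+\mathfrak m_v}$ for $v\in\Sigma$, and $\phi_\fp=\chi\nu_\fp\cdot1_{O_\fp^\times}$. The restriction of $\nu_\fp$ to units does not depend on $x$.
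\end{itemize}
Multiply the Eisenstein series by
\begin{equation}\label{eq:norm}
\pi^{-4[F:\bbQ]}L^S(2,\chi)L^S(2,\chi^2)\prod_{\fp}\gamma(1,\chi_\fp)^{-1}\prod_{v\in\Sigma}L_v(1,\chi).
\end{equation}
For $\theta^\natural$, omit $z(\chi)$ here. For $\theta$ and $\chi=1$, take the series to be zero.

The $\beta$-th Whittaker integral at $v\in\Sigma\cup S_p$ is $\Phi_v(\beta)$. So only nondegenerate $\beta$ occur, and the quadratic character $\chi_\beta$ attached to $b^2-4ac$ is trivial at these places. By \cite{Sh}, the Whittaker integral at a real place vanishes unless $\beta$ is positive there, and is then $\pi^3(\det\beta)^{1/2}$ times the exponential. Hence the series is holomorphic. Indeed $L(s,\chi\chi_\beta)$ has a pole only if $\chi=\chi_\beta=1$, and then all $[F:\bbQ]\ge2$ real integrals vanish.

Apply the differential operator \cite{Ib} that multiplies the $\beta$-th coefficient by the product over $\sigma$ of the coefficients of $Y^{k_\sigma-2}$ in $\sigma(1-bY+acY^2)^{-1}$. Restrict to $\SL_2\times\SL_2$ and take the coefficient $c=1$ in the second variable. The result is a Hilbert modular form $\mathcal E_\chi$ on $\SL_2$ of weight $(k_\sigma)$.

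\emph{Fourier coefficients.} At a finite place prime to $p$, the Whittaker integral is a finite sum of values of $\chi$ with coefficients in $W$. Outside $S$ it is such a sum times $L_v(1,\chi\chi_\beta)L_v(2,\chi)^{-1}L_v(2,\chi^2)^{-1}$; see \cite{Sh}. By the functional equation of $L(s,\chi\chi_\beta)$, the $\beta$-th coefficient is therefore the value at $\chi$ of an element of $W\pos\cG$, times
\[
L^{S\setminus\Sigma}(0,\chi^{-1}\chi_\beta)\prod_{v\in S\setminus(\Sigma\cup S_p)}\gamma(1,\chi_v\chi_{\beta,v}).
\]
Write each $\gamma$-factor as a Tate integral. It is an element of the group ring plus a multiple of $N_v\,L_v(0,\chi^{-1}\chi_\beta)$, where $N_v$ is the sum over the inertia group in $\cG$; note that the order of that group divides $q_v-1$. By Deligne and Ribet \cite{DR}, the coefficient thus comes from $W\pos\cG$. There is no pole, since $\chi_\beta\neq\bar\kappa^{\pm1}$ by (H1).

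When $\cG=\Gamma$ the coefficient is divisible by $Z$. Indeed, the Deligne--Ribet function vanishes at $\chi$ to order at least the number of $\fp$ with $\chi\chi_\beta$ trivial on $G_\fp$; see \cite{CD,Sp}. For $\theta^\natural$ the Euler factors at $p$ are restored, and \cite{DR} still applies because $K/F$ is unramified at $p$.

All this remains true after translating by $\SL_2(F_v)$ for $v\notin\Sigma\cup S_p$, or by upper triangular matrices at $v\in\Sigma$. So it remains true after applying the algebra $\mathcal H$ generated by the spherical Hecke operators outside $S$, the operators attached to the diagonal torus at $\Sigma$, and the normalized $U_p$, which replaces the index $a$ by $p^2a$.

\emph{The spectral expansion.} Let $\Pi$ be the automorphic representation of $f_x$, which is not dihedral. Let $k_v(a)$ be the value at $(a,1)$ of the kernel of $\Pi_v(h_v)$ in the Kirillov model. The Petersson product is $L^S(1,\ad f_x)/\zeta_F^S(2)$ times the product of the Kirillov products at $S$ and infinity \cite{Wa}. Combine this with the doubling identity \cite{GPR}. The first Fourier coefficient of the $\Pi$-component of $\mathcal E_\chi$ is then \eqref{eq:norm} times
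\[
\frac{L^S(1,\ad f_x\otimes\chi)}{L^S(2,\chi)L^S(2,\chi^2)L^S(1,\ad f_x)}\prod_{v\in S\cup\infty}k_v(1).
\]

At a real place the open orbit contributes
\[
(z_1+2z_2+z_3)^{-2}=-4\pi^2\int_0^\infty u\,e^{2\pi iu(z_1+2z_2+z_3)}\,du.
\]
The differential operator multiplies the integrand by $(k_\sigma-1)u^{k_\sigma-2}$, and restriction to $z_2=0$ gives a multiple of the lowest weight matrix coefficient. So $k_v(1)$ is the Fourier coefficient at $u=1$ divided by the formal degree $(k_\sigma-1)/4\pi^2$. This is $\pi^4$, up to the ignored factors.

Let $v\in S\setminus(\Sigma\cup S_p)$. The $U_v$-invariant Kirillov functions are constant on the group of squares of $1+\mathfrak m_v^i$, and for large $j$ the characteristic function of that group is one of them. So $k_v(1)$ is the inverse of its volume, which we ignore.

Let $v\in\Sigma\cup S_p$. Embed $\Pi_v$ in the normalized induction of $(\mu_1,\mu_2)$, where $\mu_1/\mu_2=\nu=\nu_v$; note that $\nu^2\neq1$. Projection to the $\nu$-eigenline of the torus operators replaces $k_v(1)$ by the coefficient of $|a|^{1/2}\mu_1(a)$ in $k_v(a)$ near $0$. In the coordinates $g=\sm1{u_1}01\sm0{-u}{u^{-1}}0\sm1{u_3}01$ one has
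\[
h_v(g)\,dg=\chi(u)\widehat\Phi_v(u_1,u,u_3)\,du_1\,d^\times u\,du_3 .
\]
So for small $a$ one has $k_v(a)=\int\widehat\phi_v(u)\chi(u)(\mu_1\mu_2)(u)^{-1}\mathcal J(au^2)\,d^\times u$, where the Bessel function $\mathcal J$ gives the action of the Weyl element. By the local functional equation, the Mellin transform of $\mathcal J$ is a product of two $\gamma$-factors. Their poles show that, for small $a$,
\[
\mathcal J(a)=|a|^{1/2}\big(\gamma(1,\nu)\mu_1(a)+\gamma(1,\nu^{-1})\mu_2(a)\big).
\]
By Tate's functional equation the required coefficient is
\[
\gamma(1,\nu)\int\widehat\phi_v(u)\,\chi\nu(u)\,du=\pm\frac{\gamma(1,\nu)}{\gamma(1,\chi\nu)}\int\phi_v(b)\,(\chi\nu)^{-1}(b)\,d^\times b.
\]
The last integral can be ignored for $v\in\Sigma$. At $\fp$ it is $\vol(O_\fp^\times)=\varepsilon(1,\mathbf 1)/L_\fp(1,\mathbf 1)$. Altogether, the $x$-component of $\mathcal E_\chi$ has first Fourier coefficient
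\begin{equation}\label{eq:coefficient}
\frac{\cL_x(\chi)}{\cL_x^\natural(1)}\prod_{v\in\Sigma}(1-q_v^{-1})^{-1}.
\end{equation}

\emph{Conclusion.} Fix a finite quotient of $\cG$, and consider the $\mathcal H$-module generated over $W$ by the corresponding $\mathcal E_\chi$. Let $\bbT$ be the Hecke algebra of its nearly ordinary part, localized at $\bar r$ and the $\bar\delta_v$. There is a map $R_\cD\to\bbT$. Indeed, the spherical operators give a deformation of $\bar r$ since $\bar V$ is absolutely irreducible, and it has the required form at $p$ by (H3). At $v\in\Sigma$ the torus operator selects an eigenvalue of Frobenius. As $\bar r(\Fr_v)\ne1$, its eigenspace is a line that is a direct summand, and local-global compatibility shows that this line is $G_v$-stable.

Take $\Delta$ from Lemma~\ref{le:bezout} for $j=J\prod_{v\in\Sigma}(1-q_v^{-1})$. Let $\theta(\chi)$ be the first Fourier coefficient of $\Delta$ applied to the projection of $\mathcal E_\chi$. By \eqref{eq:coefficient} it has the stated values, once the ignored unit is removed. The elements of $\bbT$, including the projector, are $p$-adic limits of elements of $\mathcal H$. So the integrality and the divisibility by $Z$ carry over to $\theta$, in every finite quotient and hence in the limit. The same argument gives $\theta^\natural$.
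\end{proof}

At the point $f$ the ratio $\cL^\natural(1)/J$ is $\Omega_f$ up to a unit, for every $S$, by Lemma~\ref{le:euler}. Thus Proposition~\ref{pr:L} constructs $L_{K,S}$. Writing $\theta_f$ and $A_f$ for the elements at $f$, Theorem~\ref{th:main} asserts that $\theta_f\sim A_f$.

\subsection*{Base change}
The following identity links the two sides.

\begin{proposition}\label{pr:basechange}
In the setting of Proposition~\ref{pr:L}, for each finite $H\subset\widehat\cG$ there is an element $\theta_H\in(R\otimes W)\pos T$ with
\[
\theta_H(x,\eta)=J_H(x)\prod_{\chi\in H}\cL_x(\chi\eta)/\cL_x^\natural(\chi)\qquad(\eta\in\widehat\Gamma).
\]
For $H_0\subseteq H$ as in Lemma~\ref{le:selmer}{\rm(2)},
\begin{equation}\label{eq:key}
\theta_H\prod_{\chi\in H\setminus H_0}\theta(\chi)\ \sim\ \theta_{H_0}\prod_{\chi\in H\setminus H_0}A(\chi)\,\theta_\chi .
\end{equation}
\end{proposition}

\begin{proof}
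After inverting $p$, such a $\theta_H$ exists as a multiple of $\prod_{\chi\in H}\theta_\chi$. Apply Proposition~\ref{pr:L} over $F_H$, with the Steinberg primes removed from $\Sigma$. By the inductivity of $L$- and $\gamma$-factors and Lemma~\ref{le:euler}(3), this shows that $\theta_H\prod(1-t_w/q_w^2)$ is integral, where $w$ runs over those primes. The product lies in $\bbZ_p\pos T$ and is nonzero modulo $p$. Hence $\theta_H$ is integral. Now \eqref{eq:key} follows by comparing values and using Lemma~\ref{le:selmer}(2).
\end{proof}

\section{Level raising and the main conjecture}\label{s:proof}

We continue to assume (H1)--(H3), and fix $K$ and $S$. Let $\mathbf F$ be the field generated by $K$, $\mu_{p^\infty}$ and the field cut out by $r$. Since $\PSL_2(\mco)$ is perfect, there is an element $g\in\Gal(\mathbf F/F)$ that maps to a generator $t$ of $\Gamma$ and satisfies
\[
r(g)=\sm{\kappa_0}101,\qquad\kappa_0:=\kappa(g)\equiv1\pmod p.
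\]
Use $g$ to split $\cG=G\times\Gamma$, and put $E=(t-1)(t-\kappa_0)$.

\subsection*{Auxiliary primes}
We approximate $f$ by forms of higher level, as in \cite{BD}. Call a prime $\ell\notin S$ \emph{auxiliary} if it is odd and its Frobenius lies in a given small neighborhood of $g$. Then $H^1(F_\ell,\bar V)$ is the direct sum of the unramified line and the \emph{transverse} line, which is the image of $H^1(F_\ell,\bar V^+)$. The annihilator of the latter in $H^1(F_\ell,\bar V(1))$ is also called transverse.

By (H2) and (H3), each residual local condition of $C^\flat$ at $S_0$ has $H^2=0$, and its map to local cohomology is bijective on $H^0$ and injective on $H^1$. So these conditions define a Selmer structure on $\bar V$ in the usual sense. For a set $L$ of auxiliary primes, let $\Sel_L$ be its Selmer group with the transverse condition at $L$, and $\Sel_L^*$ the dual Selmer group. They have the same dimension.

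Suppose that they vanish, and write $L=\{\ell_1,\dots,\ell_n\}$. Relaxing the condition at $\ell_i$ gives one-dimensional groups, with generators $c_i$ and $c_i^*$. Call $L$ \emph{connected} if moreover $c_n$ and $c_n^*$ are locally nonzero at each $\ell_i$ with $i<n$.

\begin{lemma}\label{le:primes}
Given $n_0$, there is a connected set of at least $n_0$ auxiliary primes, whose size is bounded independently of the neighborhood of $g$.
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the residue field of $\mco$. One has $H^1(\PSL_2(\mco),\bar V)=0$, because $H^1(\SL_2(\mathbb F),\bar V)=0$ for $p\geq 7$ and $\SL_2(\mco/p^2)\to\SL_2(\mathbb F)$ does not split. So classes with values in $\bar V$ or $\bar V(1)$ restrict injectively to $G_{\mathbf F}$. These two modules are simple and nonisomorphic over $\mathbb F_p[G_F]$, with endomorphism ring $\mathbb F$. Hence linearly independent classes take arbitrary simultaneous values on the coset $G_{\mathbf F}\,g$. By Chebotarev's theorem there is an auxiliary prime at which all of them are nonzero.

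If $\Sel_L\ne0$, choose $\ell$ at which some class of $\Sel_L$ and some class of $\Sel_L^*$ are nonzero. By Poitou--Tate duality, relaxing the condition at $\ell$ enlarges neither group. So adding $\ell$ to $L$ lowers both dimensions by one. In this way we reach $\Sel_L=0$.

It remains to show that such an $L$ becomes connected on adding one or two primes. Choose $\ell$ at which all the $c_i$ and $c_i^*$ are nonzero. Relaxing the condition at $\ell$ gives lines spanned by classes $c$ and $c^*$, both ramified at $\ell$. In the reciprocity law for $c$ and $c_i^*$, only $\ell$ and $\ell_i$ contribute, and the term at $\ell$ is nonzero. Thus $c$ is nonzero at every $\ell_i$, and likewise so is $c^*$.

If $c$ is not transverse at $\ell$, then $L\cup\{\ell\}$ is connected. Otherwise $c$ and $c^*$ span the Selmer groups of $L\cup\{\ell\}$. Add a prime $\ell'$ at which both are nonzero. By the previous paragraph the Selmer groups then vanish, and the classes attached to $\ell'$ are $c$ and $c^*$. So this set is connected.
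\end{proof}

\subsection*{A family through $f$}
For each $N\geq 1$ choose a connected set $L=L_N$, with Frobenius elements tending to $g$ and such that $r(\Fr_\ell)\equiv r(g)$ and $q_\ell\equiv\kappa_0$ modulo $p^N$. Passing to a subsequence, assume that its size $n\ge n_0$ is constant. Choose also a set $Q=Q_N$ of Taylor--Wiles primes. These are regular, have $q_v\equiv1\bmod p^N$, and are such that no nonzero class in $H^1(G_{F,S\cup L},\bar V(1))$ is trivial at all of them.

Let $R_N$ be the quotient of $R_{(S_0\cup L\cup Q,\,L\cup Q)}$ on which $\delta_\ell=\kappa$ for $\ell\in L$. The local deformations at $\ell_i$ are the conjugates of
\begin{equation}\label{eq:steinberg}
\Fr\longmapsto\sm{q_{\ell_i}}101,\qquad\tau\longmapsto\sm1{y_i}01,
\end{equation}
where $\tau$ generates tame inertia. This is a smooth condition, with the transverse line as tangent space, and it determines the Borel subgroup. As before, $R_N$ is then a finite flat reduced complete intersection, so it is classical.

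Let $B_N=\mco\pos{y_1,\dots,y_n}/(p,y)^N$. There is a deformation over $B_N$ that reduces to $r$ modulo $(y)$, is constant at the primes of $S$, and is given by \eqref{eq:steinberg} at $L$. To see this, lift through small extensions as in \cite{Ra}. Local lifts exist at $Q$ because $q_v\equiv1\bmod p^N$. By the choice of $Q$ and Poitou--Tate duality, a locally trivial obstruction class vanishes, and
\[
H^1(G_{F,S\cup L\cup Q},\bar V)\longrightarrow\bigoplus_{v\in S\cup L}H^1(F_v,\bar V)
\]
is onto. So each lift can be adjusted to the prescribed local ones. We obtain a map $R_N\to B_N$.

Over $R_N$, with $\Sigma=L\cup Q$, form $\theta,A,\theta_H$ using the set $S\cup L\cup Q$, and $\theta^\flat,A^\flat$ using $S_0\cup L\cup Q$. Map them to $B_N$ and take the limit along a nonprincipal ultrafilter, one power of the maximal ideal at a time. This replaces $W$ by the completion of its ultrapower. That is a faithfully flat extension of the kind allowed in Section~\ref{s:ca}, and we again call it $W$. We get
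\[
\theta,A\in W\pos y\pos\cG,\qquad\theta_H,\theta^\flat,A^\flat\in W\pos{y,T},
\]
and these still satisfy \eqref{eq:key}.

\begin{proposition}\label{pr:family}
These elements have the following properties.
\begin{enumerate}[\quad\rm(1)]
\item At $y=0$ one has $\theta\sim E^n\theta_f$ and $A\sim E^nA_f$, and likewise for $\theta^\flat$ and $A^\flat$. Each $\theta_H$ is nonzero.
\item There is a horizontal $P\in\mco\pos T$, independent of $n$, with $\theta_1\sim P\theta^\flat$ and $A_1\sim PA^\flat$.
\item One has $A^\flat\sim\det(EM+\diag(y))$, where $M_{in}$ and $M_{ni}$ are units for $i<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Remove $L$ from $\Sigma$. The image of the resulting deformation ring in $R_N\times\mco$ is classical, so it carries an element $\theta'$. By Lemma~\ref{le:euler}, the two components of $\theta'$ are, up to units,
\[
\theta\prod_{\ell\in L}(1-t_\ell/q_\ell^2)\qquad\text{and}\qquad\theta_f\prod_{\ell\in L}\det(1-t_\ell q_\ell^{-1}\Fr_\ell\mid V).
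\]
They agree over $B_N/(y)=\mco/p^N$. There the determinant equals $(1-t_\ell)(1-t_\ell/q_\ell)(1-t_\ell/q_\ell^2)$. Cancel the last factor, which is not a zerodivisor, and pass to the limit. The same argument applies to $A$, $\theta^\flat$ and $A^\flat$. Applied over $F_H$, it shows that $\theta_H$ is nonzero at $y=0$.

(2) Take $P=Z\prod_{v\in S\setminus S_0}P_v(t_v)$, with $P_v$ as in Lemma~\ref{le:euler}(1). It does not involve $y$ because the deformation is constant at $S$.

(3) Replace the condition at $\ell=\ell_i$ by the unramified cohomology of $V^+\otimes R_N\pos\Gamma$. The cone of this change has two pieces, with determinants $1-t_\ell$ and $(1-t_\ell)^{-1}$, so $A^\flat$ is unchanged. Now work over $B_N\pos\Gamma$ and abbreviate $t_\ell,q_\ell,y_i$ to $t,q,y$.

Let $v_+,v_0,v_-$ be the standard basis of $\mathfrak{sl}_2$. Write a local $1$-cochain as the pair of its values on $\Fr$ and $\tau$. The new condition has generators $v_+$ in degree $0$ and $(v_+,0)$ in degree $1$. From \eqref{eq:steinberg},
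\begin{align*}
dv_0&=\big((t-1)v_0-2tv_+,\ -2yv_+\big),\\
dv_-&=\big((t/q-1)v_-+(t/q)(v_0-v_+),\ yv_0-y^2v_+\big).
\end{align*}
Modulo these coboundaries, $-t(t+1)(v_+,0)$ equals $(t-1)(t-q)\xi_i+y\xi_i'$, where
\[
\xi_i=(v_-,0),\qquad\xi'_i=\big(0,\ 2tv_++q(t-1)(v_0-yv_+)\big).
\]
Residually $\xi_i$ spans the unramified line, $\xi_i'$ spans the transverse line, and $v_+$ spans $H^0(F_\ell,\bar V)$.

Let $C_0$ be a minimal model of the Selmer complex with zero local conditions at $L$. The conditions at $Q$ are residually the unramified ones, and $\Sel_L=0$. So the residual $H^1$ of $C_0$ is $\bigoplus_LH^0(F_\ell,\bar V)$, and its residual $H^2$ is dual to the span of the $c_i^*$. When the conditions at $L$ are put back, their generators of degree $0$ cancel $C_0^1$. What remains is the $n\times n$ matrix whose columns are the images of $(t-1)(t-q)\xi_i+y_i\xi'_i$ in $C_0^2$.

Residually these images are given by the local pairings with the $c_l^*$. So the $\xi'_i$ form a basis of $C_0^2$; write $\xi_i=\sum_lM_{li}\xi'_l$. Pairing with $c_n^*$ shows that $M_{ni}$ is a unit exactly when $c_n^*$ is ramified at $\ell_i$. By Poitou--Tate duality, $\xi_n-\sum_l M_{ln}\xi'_l$ is residually the localization of a nonzero multiple of $c_n$. So $M_{in}$ is a unit exactly when $c_n$ is nonzero at $\ell_i$. Since $L$ is connected, (3) follows in the limit.
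\end{proof}

\subsection*{Proof of Theorem~\ref{th:main}}
Let $\lambda$ bound the orders of the zeros of the nonzero series $A_{f,\psi}$, for $\psi\in\widehat G$. Let $j$ be the order of $\bar P$. Take the family with $n\ge2$ and $n>\lambda+j$. We record two consequences of Proposition~\ref{pr:family}.

First, let $a\ne0$, and let $A'$ be $A^\flat$ or one of the $A_\psi$. Then
\begin{equation}\label{eq:pin}
\begin{gathered}
\text{if $A'(0,\zeta_0t^a)$ vanishes to order $>\lambda$ at $t=1$ and at $t=\kappa_0$,}\\
\text{then $\zeta_0=1$ and $a=1$.}
\end{gathered}
\end{equation}
Indeed $t\mapsto\zeta_0t^a$ is unramified, so $\zeta_0$ and $\zeta_0\kappa_0^a$ must be zeros of $E$. The claim follows because $\kappa_0$ has infinite order.

Second, let $\mathbf H\subset\widehat\cG$ be a finite subgroup containing $\widehat G$ and all characters that are trivial on some $G_\fp$. Let $D\ne0$ be the product of the contents of the $\theta_{H_0}$ for $H_0\subseteq\mathbf H$. Taking contents in \eqref{eq:key}, with $H_0=H\cap\mathbf H$, shows that for every $H$
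\begin{equation}\label{eq:divides}
\prod_{\chi\in H\setminus\mathbf H}\frac{\theta(\chi)}{\ct(\theta_\chi)}\quad\text{divides}\quad D\prod_{\chi\in H\setminus\mathbf H}A(\chi)\quad\text{in }W\pos y.
\end{equation}
All these factors are nonzero, as one sees at $y=0$.

\medskip\noindent\emph{Step 1: the conjecture up to a constant.}
Write $\theta^\flat=dB$ with $d=\ct(\theta^\flat)$. We claim that $B\sim A^\flat$. For finite $H\subset\widehat\Gamma$, cancelling $P$ in \eqref{eq:divides} shows that $\prod B(\eta)$ divides $D\prod A^\flat(\eta)$, the products being over $\eta\in H\setminus\mathbf H$. Each $A^\flat(\eta)$ reduces to a unit times $y_1\cdots y_n$.

If $T$ divided $\bar B$, then $\eta(t)-1$ would divide $B(\eta)$ for almost all $\eta$. The valuations of these numbers have unbounded sum, which is impossible since $D\ne0$. So $\bar B(y,1)\neq0$. Compare the orders at $y=0$ of the reductions and let $H$ grow. This shows that $\bar B(y,1)$ has order at most $n$. It is not a unit, because $E$ divides $B(0,t)$.

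Take $H=\langle\eta\rangle$. It follows that for each $\eta\notin\mathbf H$ the series $B(\eta)$ meets $DA^\flat(\eta^{a})$ for some integer $a$. By Proposition~\ref{pr:rigid}, the primitive series $B$ has a common factor with $A^\flat(y,\zeta_0t^a)$ for some $\zeta_0$ and some $a\ne0$. The latter series is prime, by Lemma~\ref{le:irred}, so it divides $B$. Its reduction at $t=1$ has order $n$, so the quotient is a unit. Since $E^n$ divides $B(0,t)$, assertion \eqref{eq:pin} gives $\zeta_0=1$ and $a=1$. Therefore
\begin{equation}\label{eq:rational}
\theta^\flat\sim dA^\flat\qquad\text{and}\qquad\theta_{f,1}\sim d(0)A_{f,1},\quad d(0)\neq0.
\end{equation}
This step has not used (H4). From now on put $u=\theta_f/A_f$.

\medskip\noindent\emph{Step 2: $d$ is a unit.}
Let $\eta_1\in\widehat\Gamma$ have order $p$. Suppose first that $F\ne\bbQ$ and that $\eta_1$ is unramified and nontrivial at every $\fp$. Then $Z(\eta_1)\sim z(\eta_1)$. So over $R_N$,
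\[
\theta^\flat(\eta_1)\sim\theta^\natural(\eta_1)\qquad\text{and}\qquad A^\flat(\eta_1)\sim\det C^\natural(\eta_1).
\]
Modulo $\eta_1(t)-1$, the right sides are congruent to their values at the trivial character, and both values are $J$ up to a unit. In the limit, $\theta^\flat(y,1)$ and $A^\flat(y,1)$ thus have the same reduction up to a unit. That reduction is nonzero, so $d$ is a unit.

In general, $\eta_1$ is nontrivial at every $\fp$ by (H4). By the Grunwald--Wang theorem there is a character $\psi$ of order $p$ that is ramified at every $\fp$, and such that $\psi\eta_1^{-1}$ is unramified and nontrivial at those $\fp$ where $\eta_1$ is ramified. Put $H=\langle\psi\rangle$. The field $F_H$ falls under the case just treated.

The valuation of $d(0)$ does not depend on $K$ or $S$, so here we may take $K=F_H$. By Shapiro's lemma, the result over $F_H$ says that $\theta_{f,H}\sim\prod_{\chi\in H}A_{f,\chi}$. Then \eqref{eq:key} at the point $f$, with $H_0=1$, gives
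\[
u_1\prod_{\chi\in H\setminus\{1\}}\frac{u_\chi}{u(\chi)}\sim1 .
\]
Evaluating at $t=1$ shows that $d(0)$ is a unit. Hence so are $d$ and $u_1$. This proves the theorem for $K=F$.

\medskip\noindent\emph{Step 3: $u\in W\pos\cG[1/p]$.}
Apply \eqref{eq:rational} over $F_H$, for any finite $H\subset\widehat\cG$. It shows that $\prod_{\chi\in H}u_\chi$ is a constant times a unit. Now use Lemma~\ref{le:separate}.

\medskip\noindent\emph{Step 4: $u$ is integral.}
Let $\psi\in\widehat G$. Since $G$ is a $p$-group, Steps 1 and 2 show that both $\theta_\psi$ and $A_\psi$ reduce to a unit times $T^j\bar A^\flat$. By Lemma~\ref{le:irred}, each of them is primitive, and is the product of one prime that is not horizontal and a horizontal series with at most $j$ zeros at $y=0$.

Take $\eta\in\widehat\Gamma$ of large order and $H=\langle\psi\eta\rangle$. By \eqref{eq:special} and \eqref{eq:divides}, the series $\theta(\psi\eta)$ meets $DA(\psi^{a_\eta}\eta^{a_\eta})$ for some integer $a_\eta$. Pass to a subsequence on which $\psi^{a_\eta}$ is constant, and apply Proposition~\ref{pr:rigid}. The prime factor of $\theta_\psi$ that is not horizontal then divides $A_{\psi^a}(y,\zeta_0t^a)$ for some $\zeta_0$ and some $a\ne0$. At $y=0$ this factor vanishes to order at least $n-j>\lambda$ at $t=1$ and $t=\kappa_0$. By \eqref{eq:pin} we get $\zeta_0=1$ and $a=1$.

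Consequently there is a horizontal $h\in W\pos{y,T}$ such that $A_\psi$ divides $h\theta_\psi$ for all $\psi$. So $A$ divides $|G|\,h\theta$ in $W\pos y\pos\cG$. Now $A$ is not a zerodivisor modulo $\varpi$, because $\bar A_1\neq0$ and $G$ is a $p$-group. Hence $A$ divides $h\theta$. Setting $y=0$ and cancelling $E^n$ shows that $h(0,t)u$ is integral. As $h(0,t)$ is not a zerodivisor modulo $\varpi$, Step 3 implies that $u\in W\pos\cG$. This ring is local and $u_1$ is a unit, so $u$ is a unit. \qed

\subsection*{Periods and zeta elements}
We close with two applications.

\begin{corollary}\label{co:periods}
Assume {\rm(H1)--(H4)}.
\begin{enumerate}[\quad\rm(1)]
\item Let $\chi$ be a character of $G_{F,S}$ of $p$-power order that is nontrivial on every $G_\fp$. Then $\cL(\chi)/\Omega_f$ generates the Fitting ideal of the dual of the Selmer group $H^1(C(\chi)\otimes\bbQ_p/\bbZ_p)$.
\item Let $K/F$ be an abelian $p$-extension with only one prime above each $\fp$. Then the base change $f_K$ satisfies $\Omega_{f_K}\sim\Omega_f^{[K:F]}$.
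\end{enumerate}
\end{corollary}

\begin{proof}
For (1), evaluate Theorem~\ref{th:main} at $\chi$. For (2), let $H$ be the character group of $K/F$. By Lemma~\ref{le:selmer}(2) and part (1),
\[
\Omega_{f_K}\sim\frac{\prod_{\chi\in H}\cL^\natural(\chi)}{J_H}\sim\frac{\cL^\natural(1)}{J}\prod_{\chi\ne1}\frac{\cL(\chi)}{A_f(\chi)}\sim\Omega_f^{[K:F]}.\qedhere
\]
\end{proof}

\begin{remark}
Theorem~\ref{th:main} answers the question of \cite{IKMU} for $p$-extensions. Let $C^{\rm ord}$ be the Selmer complex of $f$ over $W\pos\cG$ with $V^0$ in place of $V^+$. The cone of $C\to C^{\rm ord}$ is $\bigoplus_\fp\RG(F_\fp,W\pos\cG)$. Fix bases $b_K$ of the inverse determinant of this cone, compatibly in $K$. The theorem says that $L_{K,S}\,b_K$ is a basis of the inverse determinant of $C^{\rm ord}$. By the construction of Burns and Sano \cite{BuS}, it gives an integral element of the $[F:\bbQ]$-th exterior bidual of $H^1(C^{\rm ord})$. These elements inherit the norm relations of the $L_{K,S}$. They thus form an Euler system of rank $[F:\bbQ]$ whose restrictions at $p$ are the $p$-adic $L$-functions.
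\end{remark}

\end{document}
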